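\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\lsim}{\preccurlyeq}
\newcommand{\gsim}{\succcurlyeq}
\newcommand{\area}{\operatorname{area}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\step}[1]{\par\medskip\noindent\emph{#1}\par\smallskip\noindent}

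\begin{document}
\title[Lebesgue density at the boundary of quadratic Siegel disks]{On Lebesgue density at the boundary of quadratic Siegel disks and Mother Hedgehogs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the set of points whose orbits stay near a quadratic Siegel disk. For a class of rotation numbers containing all Diophantine numbers, and all numbers whose $n$-th partial quotient is bounded by a fixed iterated exponential of $n$, we prove that every boundary point of the disk is a Lebesgue density point of this set if and only if the boundary contains the critical point. For almost every rotation number, every boundary point is a measurable deep point. This extends theorems of McMullen and of Qu, Qiao and Zhang, which concern null sets of rotation numbers. The density theorem also holds for Mother Hedgehogs. As an application, for rotation numbers in our class the Julia set has positive area whenever the fixed point is Cremer or the Siegel boundary misses the critical point.
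\end{abstract}
\maketitle

\section{Introduction}
Consider the quadratic polynomial
$$P_\alpha(z)=e^{2\pi i\alpha}z+z^2,$$
where $\alpha=[a_1,a_2,\dots]\in(0,1)$ is irrational, with convergents $p_n/q_n$. Its critical point is $c_\alpha=-e^{2\pi i\alpha}/2$. There is a Siegel disk $\Delta_\alpha$ about $0$ exactly when $\alpha$ is a Brjuno number \cite{Yo1}. Otherwise $0$ is a Cremer point, and we put $\Delta_\alpha=\emptyset$. Write $X(r)$ for the $r$-neighborhood of a set $X$, and let
$$K_r(P_\alpha):=\{z:P_\alpha^n(z)\in\Delta_\alpha(r)\text{ for all }n\ge0\}.$$
A point $x$ is a \emph{measurable deep point} of a set $X$ if $\area(\B(x,s)\setminus X)=O(s^{2+\beta})$ for some $\beta>0$, where $\B(x,s)$ is the disk of center $x$ and radius $s$.

\begin{theoremA}[McMullen \cite{Mc2}; Qu, Qiao and Zhang \cite{QQZ}]
Let $r>0$. For $\alpha$ of bounded type, all points of $\partial\Delta_\alpha$ are measurable deep points of $K_r(P_\alpha)$. For $\alpha\in\mathcal E_0$, they are Lebesgue density points of $K_r(P_\alpha)$.
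\end{theoremA}

\begin{remark}
The numbers in the class $\mathcal E_0$ of \cite{QQZ} satisfy the Petersen--Zakeri condition $\log a_n=O(\sqrt n)$ of \cite{PZ}. In addition their entries are uniformly bounded on infinitely many runs $s<k\le(1+C)s$, where $C$ is a large constant. So $\mathcal E_0$ has measure zero.
\end{remark}

Our purpose is to find how far Theorem A extends. Let $\log^*x$ be the number of times the logarithm must be applied to $x$ to reach a value at most $1$. Let $\kappa>0$ be a small universal constant, to be fixed in Section \ref{s6}. A block of $\ell$ consecutive entries of $\alpha$ is called \emph{tame} if $\ell\ge1/\kappa$ and at most $\kappa\log\ell$ of its entries satisfy $\log^*a_k>\kappa\log\ell$. We write $\alpha\in\mathcal E_*$ if some tail of the expansion of $\alpha$ is a concatenation of tame blocks whose lengths satisfy $\ell_{l+1}\le\ell_l^2$. Here are two subclasses.
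\begin{itemize}
\item[(E1)] All $\alpha$ with $\log^*a_n=o(\log n)$, by taking dyadic blocks. This holds if $a_n\le\exp\circ\dots\circ\exp(n)$ with any fixed number of exponentials. In particular it holds for all Diophantine numbers, for the Petersen--Zakeri class and for $\mathcal E_0$.
\item[(E2)] All $\alpha$ such that, eventually, any $p$ consecutive entries include at most $l$ entries greater than $M$. Here $l$ and $M$ are arbitrary and $p\ge p(l,M)$. The large entries are unrestricted.
\end{itemize}

\begin{theorem}\label{T1}
Let $\alpha$ be a Brjuno number.
\begin{itemize}
\item[(1)] If $\alpha\in\mathcal E_*$ and $c_\alpha\in\partial\Delta_\alpha$, then for all $r>0$, all points of $\partial\Delta_\alpha$ are Lebesgue density points of $K_r(P_\alpha)$.
\item[(2)] If $c_\alpha\notin\partial\Delta_\alpha$, then for all small $r>0$, some point of $\partial\Delta_\alpha$ is not a Lebesgue density point of $K_r(P_\alpha)$.
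\end{itemize}
\end{theorem}

We have $c_\alpha\in\partial\Delta_\alpha$ for all Herman numbers, which include the Diophantine ones \cite{He,Yo2}. Thus the conclusion of (1) holds for \emph{every Diophantine number}. There are Brjuno numbers with $c_\alpha\notin\partial\Delta_\alpha$ (Herman, see \cite{Do}), so Theorem A does not extend to all Brjuno numbers.

We also obtain McMullen's power estimate, under a condition which holds for almost every $\alpha$ by the theorem of Khinchin and L\'evy.

\begin{theorem}\label{T2}
If $\log q_n=O(n)$, there is $\beta>0$ such that for each $r>0$,
$$\area(\B(x,s)\setminus K_r(P_\alpha))=O(s^{2+\beta})\quad\text{uniformly in }x\in\partial\Delta_\alpha.$$
\end{theorem}

Theorem \ref{T1}(1) is a case of a statement that needs no Siegel disk. Let $H_\alpha$ be the union of $\Delta_\alpha$ and the postcritical set of $P_\alpha$. It is called the \emph{Mother Hedgehog}. For the following facts see \cite[\S\S1.1--1.2]{DL1}, \cite{DL2} and \cite[\S\S1.1--1.2]{Lim}.

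\begin{theoremB}[Dudko and Lyubich; Lim]
For every irrational $\alpha$, the set $H_\alpha$ is a full continuum containing $0$ and $c_\alpha$, and $P_\alpha$ maps it homeomorphically onto itself. It depends continuously on the irrational number $\alpha$ in the Hausdorff metric. The postcritical set has zero area.
\end{theoremB}

\begin{theorem}\label{T3}
For all $\alpha\in\mathcal E_*$ and $r>0$, every point of $H_\alpha$ is a Lebesgue density point of
$$K_r(H_\alpha):=\{z:P_\alpha^n(z)\in H_\alpha(r)\text{ for all }n\ge0\}.$$
\end{theorem}

Theorem A is an ingredient in Buff and Ch\'eritat's construction of Julia sets of positive area \cite{BC}. Theorem \ref{T3} gives such Julia sets directly.

\begin{corollary}\label{C1}
Let $\alpha\in\mathcal E_*$. If $0$ is a Cremer point, or if $\alpha$ is Brjuno and $c_\alpha\notin\partial\Delta_\alpha$, then the Julia set of $P_\alpha$ has positive area.
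\end{corollary}

Qiao and Qu \cite{QQ} proved this corollary for the subclass (E2), and conjectured it for all $\alpha$. We do not settle their conjecture. Nor do we decide whether Theorem \ref{T1}(1) holds for all Herman numbers. Our method does not cover long runs of tower growth, such as $a_{n+1}\ge e^{a_n}$.

The proof in \cite{QQZ} uses David surgery. We use instead the a priori bounds of Dudko--Lyubich \cite{DL1} and Dudko--Lim \cite{DLi}, prove uniform estimates for bounded type, and pass to the limit. We surround the Siegel disk by nested traps $T_n$, which are variants of the pseudo-Siegel disks of \cite{DL1}. An escaping orbit passes near the critical point at every scale, as in \cite{Mc2} and \cite[Proposition 2.1]{QQZ}. At each passage, some nearby points fall into a much deeper trap. This scheme goes back to \cite{BC} and \cite{AL}, and it was combined with pseudo-Siegel disks in \cite{QQ}.

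The main new estimate is Proposition \ref{area}. It shows that the proportion of points falling into the deeper trap is at least $C^{-\log^*}$ of the entries crossed. Behind it is the exponential growth of heights from one level to the next, familiar from the work of Yoccoz \cite{Yo2} and Cheraghi \cite{Ch}.

\section{The external map}\label{s2}
\subsection{Basic notations}
In Sections \ref{s2}--\ref{s5} and in the appendix, $\alpha$ is of bounded type.
\begin{itemize}
\item[(1)] ``Universal'', ``uniform'' and ``bounded'' mean independent of $\alpha$ and of the levels considered. The letters $C>1$ and $\lambda\in(0,1)$ denote universal constants, which may change from line to line. We write $a\lsim b$ for $a\le Cb$, and $a\asymp b$ for $a\lsim b\lsim a$. All levels are at least a universal integer $n_*$, which we enlarge finitely many times.

\item[(2)] Euclidean distance is $d$, and hyperbolic distance in a domain $\mathcal D$ is $d_{\mathcal D}$. For a disk or square $D$, $tD$ is its concentric dilate by the factor $t$. For an open interval $I$, let $\C_I=(\C\setminus\R)\cup I$.

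\item[(3)] Put $f=P_\alpha$, $c=c_\alpha$, $v=f(c)$ and $\iota(z)=2c-z$. Then $f\circ\iota=f$ and $f(z)-v=(z-c)^2$. The set $Z=\overline{\Delta_\alpha}$ is a closed quasidisk with $c\in\partial Z$ (see \cite{Do}). Let $\rho$ be the hyperbolic density of $\Omega=\C\setminus Z$. On bounded sets $\rho\asymp1/d(\cdot,Z)$. Inverse branches of $f$ contract $\rho$.

\item[(4)] Put $\ee(w)=ce^{-2\pi iw}$ and $\ZZ=\ee^{-1}(Z)$. Let $\Psi:\HH\to\C\setminus\ZZ$ be the conformal map, extended to $\R$, with $\Psi(0)=0$ and $\Psi(w+1)=\Psi(w)+1$. Let $\psi=\ee\circ\Psi$.

\item[(5)] The \emph{external map} $g:\R\to\R$ satisfies $\psi\circ g=f\circ\psi$. We choose it so that $g(h(t))=h(t-\alpha)$, where $h$ is an increasing homeomorphism with $h(0)=0$ and $h(t+1)=h(t)+1$. The measure $\nu(I)=|h^{-1}(I)|$ is $g$-invariant.

\item[(6)] Put $\eta_n=|q_n\alpha-p_n|\asymp1/q_{n+1}$, so that $\eta_n=a_{n+2}\eta_{n+1}+\eta_{n+2}$. The points $j\alpha$, $0\le j<q_{n+1}$, cut $\R/\Z$ into arcs with lengths in $[\eta_n,2\eta_n)$.
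\end{itemize}

Define $\delta_n(x)$ by $\nu([x-\delta_n(x),x+\delta_n(x)])=\eta_n$. It is $1$-Lipschitz in $x$ and decreasing in $n$. For $0<\epsilon\le1$ set
$$T_n^\epsilon:=Z\cup\{\psi(x+iy):0<y<\epsilon\delta_n(x)\}.$$
The Jordan domain $T_n:=T_n^1$ is the \emph{trap of level $n$}. We also put $T_\infty=Z$ and $\T_n=\ee^{-1}(T_n)$.

\subsection{A priori bounds}
We use two known results. The second is \cite[Theorem A]{DLi} for the bubble of generation $0$.

\begin{theorem}[Dudko and Lyubich {\cite[Theorem 1.1]{DL1}}]\label{DL}
Let $I^-,I,I^+$ be consecutive intervals of $\nu$-measure $\eta_n$. The curves in $\widehat\C\setminus Z$ joining $\psi(I)$ to $\partial Z\setminus\psi(I^-\cup I\cup I^+)$ have bounded extremal width.
\end{theorem}

\begin{theorem}[Dudko and Lim]\label{DLi}
The set $\iota(Z)$ lies in a uniform closed quasidisk $\widehat B$ with $\widehat B\cap Z=\{c\}$. Every point of $\widehat B\setminus\{c\}$ is at bounded $d_\Omega$-distance from the geodesic $\gamma(y)=\psi(iy)$, $y>0$.
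\end{theorem}

\begin{lemma}\label{john}
We have $d(z,Z)\asymp|z-c|$ for $z\in\gamma((0,1])\cup\iota(Z)$. For $y'\le y\le1$,
$$(y'/y)^C\lsim|\gamma(y')-c|/|\gamma(y)-c|\lsim(y'/y)^{1/C}.$$
\end{lemma}
\begin{proof}
Quasidisks are John domains, and $\diam\widehat B\ge1/2$. So $\widehat B$ contains an arc $\omega(u)$, $0\le u\le u_0\asymp1$, parametrized by length, with $\omega(0)=c$ and $d(\omega(u),Z)\asymp|\omega(u)-c|\asymp u$. In the parameter $\log u$ it is a uniform quasigeodesic ray of $\Omega$. It stays near $\gamma$, so it is at bounded Hausdorff $d_\Omega$-distance from $\gamma((0,1])$, and $\log u$ and $\log y$ are related by a uniform quasi-isometry of half-lines. This gives the assertions on $\gamma$. The one on $\iota(Z)$ follows from Theorem \ref{DLi}.
\end{proof}

Let $\mathcal B=\psi^{-1}(\iota(Z))$. Since $f:\Omega\setminus\iota(Z)\to\Omega$ is a covering of punctured disks, it lifts to a conformal isomorphism $F:\HH\setminus\mathcal B\to\HH$. The lift can be chosen to extend $g$ on any given component of $\R\setminus\Z$. By Theorem \ref{DLi}, $\mathcal B$ lies in $\{x+iy:d(x,\Z)\le Cy\}$. Reflection in $\R$ gives two properties.
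\begin{itemize}
\item[(U1)] If none of the open intervals $I,\dots,g^{j-1}(I)$ contains an integer, then $g^{-j}$ extends to a univalent map $\C_{g^j(I)}\to\C_I$. On $\HH$ this map lifts a branch of $f^{-j}$.
\item[(U2)] The map $g$ extends univalently to $\B(x,d(x,\Z)/C)$. On the upper half of this disk it lifts $f$.
\end{itemize}

Let $\mathcal P_n=\bigcup_{0\le l<q_{n+1}}g^{-l}(\Z)$, and let
$$J_n(x)=1+\min_{p\in\mathcal P_n}\nu([x,p])/\eta_{n+1}.$$
Real bounds for $g$ are established in \cite{DLi}. We prove the form that we need in Appendix A.

\begin{proposition}\label{real}
\begin{itemize}
\item[(a)] Intersecting closed intervals of $\nu$-measure $\eta_n$ have comparable lengths, and $\delta_{n+j}\lsim\lambda^j\delta_n$.
\item[(b)] $\delta_{n+1}(0)\asymp\delta_n(0)$.
\item[(c)] For $|j|\le q_{n+1}$, the map $g^j$ is uniformly quasisymmetric on every interval of $\nu$-measure $2\eta_n$.
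\item[(d)] $\delta_{n+1}(x)\asymp\delta_n(x)/J_n(x)^2$.
\end{itemize}
\end{proposition}

By (a), $\delta_n$ varies by a bounded factor on an interval of $\nu$-measure $\lsim\eta_n$. By (d) and $\eta_{n+2}\le\eta_n/2$,
\begin{equation}\label{lower}
\delta_m\gsim(\eta_m/\eta_n)^C\delta_n\qquad(m\ge n).
\end{equation}
Put $\zeta_k=\gamma(\delta_k(0)/2)$ and $r_k=|\zeta_k-c|$. Lemma \ref{john} gives
\begin{equation}\label{rk}
r_{k+1}\asymp r_k\asymp d(\zeta_k,Z),\qquad r_{k+j}\lsim\lambda^jr_k.
\end{equation}

\section{Quasiconformal coordinates on the traps}\label{s3}
In this section we uniformize $\T_n$ so that arcs of $\nu$-measure $\eta_n$ get about unit length. The tool is that many rotations of $Z$ extend to the trap with bounded dilatation.

\subsection{The height function}
Fix $n$ and put $Q=\lfloor1/\eta_n\rfloor$. Let $s_n:\R\to\R$ be piecewise linear with $s_n(h(l/Q))=l$ for $l\in\Z$. Then $s_n'\asymp1/\delta_n$ and $|s_n(h(t))-Qt|\le1$. Since $\delta_n$ is $1$-Lipschitz, the \emph{collar coordinate}
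$$\Psi(x+iy)\longmapsto s_n(x)+i\Big(\frac{y}{\delta_n(x)}-1\Big),\qquad0\le y\le\delta_n(x),$$
is uniformly quasiconformal onto the strip $-1\le\im w\le0$. It sends $\partial\T_n$ to $\R$.

For $\beta\in\R$, let $R_\beta:\ZZ\to\ZZ$ be the lift of a rotation of the Siegel disk given on the boundary by $\Psi(h(t))\mapsto\Psi(h(t+\beta))$. Thus $R_{-\alpha}$ lifts $f$. Let
$$\Lambda_n=\{p+j\alpha:p\in\Z,\ |j|\le q_{n+1}\}.$$

\begin{lemma}\label{ext}
Let $\beta\in\Lambda_n$ and $|\sigma-Q\beta|\le2$. Then $R_\beta$ extends to a uniformly quasiconformal homeomorphism of $\T_n$. In the collar coordinate the extension is $w+\sigma+O(1)$, and it equals $w+\sigma$ on $\R$.
\end{lemma}
\begin{proof}
On the lower side of the strip, $R_\beta$ is a map $\phi$ with $|\phi(s)-s-\sigma|\le4$. Intervals of $\nu$-measure $\eta_n$ have $s_n$-length $\asymp1$. So $\phi$ is uniformly quasisymmetric on $\R$ by Proposition \ref{real}(c).

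Take the map which is $\phi-\sigma$ on the lower side and the identity on the upper side, and conjugate it by $w\mapsto-e^{\pi w}$. We get a homeomorphism of $\R$ which changes absolute values by a bounded factor and is uniformly quasisymmetric on each interval $\pm[u,4u]$. Hence it is uniformly quasisymmetric. Its Beurling--Ahlfors extension also changes absolute values by a bounded factor. Transfer this extension to the strip and add $\sigma$. The result glues with $R_\beta$, because $\partial\ZZ$ is locally a quasiarc and hence removable.
\end{proof}

We write $\tau_\beta$ for the extension with $\sigma=Q\beta$.

\begin{proposition}\label{coord}
There is a uniformly quasiconformal map $\Phi_n$ from $\T_n$ onto the lower half-plane which agrees with the collar coordinate on $\partial\T_n$. Together with the \emph{height} $Y_n=-\im\Phi_n$, it has the following properties.
\begin{itemize}
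\item[(i)] For $\beta\in\Lambda_n$, the points $\Phi_n(\tau_\beta z)$ and $\Phi_n(z)+Q\beta$ are at bounded hyperbolic distance.
\item[(ii)] Let $z=\Psi(x+iy)\in\T_n$. If $y\ge\delta_n(x)/2$ then $|\Phi_n(z)-s_n(x)|\lsim1$. If $y\le\delta_n(x)/2$ then $Y_n(z)\gsim1$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $\varphi$ be a conformal map from $\T_n$ onto the lower half-plane commuting with translation by $1$. In the collar coordinate its boundary values form an increasing homeomorphism $\chi$ of $\R$ with $\chi(s+Q)=\chi(s)+1$. Every $\sigma\in\R$ is within distance $2$ of $Q\Lambda_n$. By Lemma \ref{ext}, all the maps $\chi(\chi^{-1}(\cdot)+\sigma)$ are therefore uniformly quasisymmetric.

Fix $u>0$ and consider the ratio
$$\frac{\chi(s+u)-\chi(s)}{\chi(s)-\chi(s-u)}.$$
Its numerator and denominator have the same mean over a period, so it equals $1$ for some $s$. Applying the maps above, it is $\asymp1$ for every $s$. Thus $\chi$ is uniformly quasisymmetric. Let $\Phi_n$ be $\varphi$ followed by the Beurling--Ahlfors extension of $\chi^{-1}$.

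A uniformly quasiconformal self-map of a half-plane which fixes the boundary moves points a bounded hyperbolic distance. This gives (i). Written in the collar coordinate, $\Phi_n$ is the identity on $\R$. By reflection it is uniformly quasiconformal on $|\im w|<1$. So it is uniformly quasisymmetric on subsets of $|\im w|\le3/4$ of bounded diameter. In particular the image of $|\im w|<1/2$ contains a strip of definite width about $\R$. This gives (ii).
\end{proof}

Recall that uniformly quasiconformal maps between simply connected domains are hyperbolic quasi-isometries, and are locally H\"older, with uniform constants. In particular $Y_n$ changes by a bounded factor over a bounded hyperbolic distance. For $z\in\T_n$ put
$$d_n(z)=d(z,\partial\T_n),\qquad D_n(z)=\B(z,d_n(z)/4).$$

\subsection{Points of large height}
\begin{lemma}\label{high}
There is a universal $\vartheta\in(0,1)$ such that the following holds when $Y=Y_n(z)$ is large.
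\begin{itemize}
\item[(a)] $d(z,\ZZ)\lsim Y^{-\vartheta}d_n(z)$.
\item[(b)] If $z=\Psi(x+iy)$, then $y\le\delta_n(x)\exp(-Y^\vartheta/C)$.
\item[(c)] Let $m\ge n$ and $z\in\T_m$, with $d_m(z)\ge\epsilon d_n(z)$. If $Y$ is large in terms of $\epsilon$, then $Y_m(z)\gsim\eta_n/\eta_m$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $M$ be a large universal constant. In $[0,Y\eta_n]$ choose $\asymp Y$ numbers of the form $\beta=p+j\alpha$, $0\le j<q_{n+1}$, at mutual distances at least $M\eta_n$. By Proposition \ref{coord}(i), the points $\tau_\beta(z)$ lie in a hyperbolic ball of bounded radius. So two of them, given by $\beta_1\ne\beta_2$, are at hyperbolic distance $\lsim Y^{-1/2}$. By H\"older continuity the point $z'=\tau_{\beta_1}^{-1}\tau_{\beta_2}(z)$ satisfies
\begin{equation}\label{pigeon}
|z'-z|\lsim Y^{-\vartheta}d_n(z).
\end{equation}

(a) We may assume $z=\Psi(x+iy)$ with $y>0$. Then $z'=\Psi(x'+iy')$, and $|s_n(x')-s_n(x)|\ge M/2-C$ by Lemma \ref{ext}. For $M$ large this gives $|x'-x|\ge\delta_n(x)>y$. By Koebe's theorem $|z'-z|\gsim d(z,\ZZ)$, and (a) follows.

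(b) Follow the image under $\Psi$ of the vertical segment from $x+i\delta_n(x)/2$ to $x+iy$. The height starts at a bounded value and ends at $Y$. So some subarc has $\T_n$-hyperbolic length at least $1$ and lies at height $\gsim Y$. By (a), its hyperbolic length in $\C\setminus\ZZ$ is $\gsim Y^\vartheta$. This length is at most $\log(\delta_n(x)/y)$.

(c) Choose $z_1\in\ZZ$ near $z$ by (a), and apply \eqref{pigeon} to $z_1$. On $\ZZ$ we have $\tau_{\beta_1}^{-1}\tau_{\beta_2}=R_\beta$, where $\beta=\beta_2-\beta_1\in\Lambda_n\subset\Lambda_m$ and $|\beta|\ge\eta_n$. Both $z_1$ and $R_\beta(z_1)$ lie in $D_m(z)$. Proposition \ref{coord}(i) at level $m$ now gives $|\beta|/\eta_m\lsim Y_m(z_1)\asymp Y_m(z)$.
\end{proof}

\subsection{The critical point and the critical value}
Recall that $\ee(0)=c$. Put $w_k=\Psi(i\delta_k(0)/2)$. By Koebe's theorem and Lemma \ref{john}, $d_k(w_k)\asymp d(w_k,\ZZ)\asymp|w_k|\asymp r_k$.

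\begin{lemma}\label{tip}
We have $d_k(0)\gsim r_k$, $Y_k(0)\lsim1$ and $\B(v,r_k^2/C)\subset T_k$.
\end{lemma}
\begin{proof}
For $l\ge k$, the vertical arc from $w_l$ to $w_{l+1}$ has bounded length in $\C\setminus\ZZ$ by Proposition \ref{real}(b). A definite hyperbolic neighborhood of it lies in $\T_k$. So $d_{\T_k}(w_l,w_{l+1})\lsim1$.

Suppose $d_k(0)\le r_{k+j}$. For $k\le l\le k+j$ we get $d_k(w_l)\lsim r_l\asymp d(w_l,\ZZ)$. Hence $Y_k(w_l)\asymp1$, by Lemma \ref{high}(a) and Proposition \ref{coord}(ii). It follows that $|\Phi_k(w_{k+j})-\Phi_k(w_k)|\lsim j$, and so
$$d_{\T_k}(w_k,w_{k+j})\lsim\log(j+2).$$
On the other hand $d_k(w_{k+j})/d_k(w_k)\lsim\lambda^j$, so this distance is at least $j/C-C$. Thus $j$ is bounded, and $d_k(0)\gsim r_k$ by \eqref{rk}. Then $w_{k+j}\in D_k(0)$ for some bounded $j$, which gives $Y_k(0)\lsim1$.

The extension $\tau_{-\alpha}$ at level $k$ is uniformly quasisymmetric on $2D_k(0)$. Take $z_1\in\ZZ\cap\partial D_k(0)$. Then
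$$|\ee(\tau_{-\alpha}z_1)-v|=|\ee(z_1)-c|^2\asymp r_k^2.$$
So $\tau_{-\alpha}(D_k(0))\subset\T_k$ contains a disk of radius $\gsim r_k^2$ about the lift $\tau_{-\alpha}(0)$ of $v$.
\end{proof}

\section{Uniform bounds for the area of the traps}\label{s4}
We show that a definite part of a disk at height $Y$ is covered by disks of a deeper level whose height is exponentially larger. The first lemma finds such a disk next to any point far inside a fjord.

\begin{lemma}\label{chart}
Let $X$ be large, and let $w=\Psi(x+iy)$ with $\delta_{m+1}(x)\le y\le\delta_m(x)/X^4$. There is $z'\in\T_{m+1}$ with $Y_{m+1}(z')\ge X$ such that, with $d'=d_{m+1}(z')$:
\begin{itemize}
\item[(i)] $|w-z'|\lsim d'$;
\item[(ii)] for $0<u\le d'$, the disk $\B(w,u)$ contains a disk of radius $\gsim u$ disjoint from $\ZZ$;
\item[(iii)] if $w\in\partial\T_{m+1}$ and $|\Phi_{m+1}(z)-\Phi_{m+1}(w)|\le2X$, then $|z-z'|\lsim d'$.
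\end{itemize}
\end{lemma}
\begin{proof}
Put $\delta=\delta_m(x)$ and $J=\min\{J_m(x),\delta/y\}$. By Proposition \ref{real}(d), $J\gsim X^2$. Choose $x'$ between $x$ and the $\nu$-nearest point of $\mathcal P_m$ with $J_m(x')=J$. Then
$$|x-x'|\lsim\sum_{l\ge0}\frac{\delta}{(J+l)^2}\asymp\frac\delta J.$$
Let $S$ be the square with center $s'=s_{m+1}(x')$ and half-side $J/8$. On $s_{m+1}^{-1}(S\cap\R)$ we have $J_m\asymp J$, and so $\delta_{m+1}\asymp\delta/J^2$. Define $\xi=\Phi_{m+1}^{-1}$ on the lower half of $S$. On the upper half define
$$\xi(s_{m+1}(t)+iu)=\Psi\big(t+i\delta_{m+1}(t)+iu\delta/J^2\big).$$
The two definitions agree on $\R$, and their images lie on opposite sides of $\partial\T_{m+1}$. So $\xi$ is a uniformly quasiconformal embedding, and it is uniformly quasisymmetric on $\frac78S$.

Put $z'=\xi(s'-iJ/16)$ and $w'=\xi(s'+iJ/16)$. Then $Y_{m+1}(z')=J/16\ge X$, and $w'=\Psi(x'+iy')$ with $y'\asymp\delta/J$. Quasisymmetry and Koebe's theorem give
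$$d'\asymp\diam\xi(\tfrac12S)\asymp d(w',\ZZ).$$
By the choice of $J$, one of two cases occurs. In the first, $x'=x$ and $w=\xi(s'+iu_0)$ with $0\le u_0\le J/16$. Then (i) is clear, and (ii) follows by applying $\xi$ to the disks $\B(s'+i(u_0+2t),t)$, $0<t\le J/64$. In the second, $w$ is at bounded hyperbolic distance from $w'$ in $\C\setminus\ZZ$. Then $|w-w'|\lsim d(w,\ZZ)\asymp d'$, which gives (i) and (ii).

Finally, if $w\in\partial\T_{m+1}$ then $\delta/y\asymp J_m(x)^2$. So $J=J_m(x)$ and $w=\xi(s')$. A point $z$ as in (iii) then lies in $\xi(\frac12S)$.
\end{proof}

For $U$ large put $U^+=\exp(U^{\vartheta/2})$.

\begin{lemma}\label{stepl}
Let $U$ be larger than a universal constant, and put $X=(U^+)^2$. Given $n$, let $m$ be the largest integer with $\eta_n/\eta_m\le X$. Let $Y_n(z_0)\ge U$ and $D=D_n(z_0)$. Then $3D\subset\T_m$. Moreover, $D$ contains disjoint disks $D_{m+1}(z')$ with $Y_{m+1}(z')\ge U^+$ whose total area is $\gsim\area(D)$.
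\end{lemma}
\begin{proof}
Put $d_0=d_n(z_0)$. On $3D$ we have $Y_n\gsim U$. By Lemma \ref{high}(b) and \eqref{lower}, every point $\Psi(x+iy)\in3D$ satisfies
\begin{equation}\label{deep}
y\lsim\exp(-U^\vartheta/C)\,(\eta_n/\eta_l)^C\,\delta_l(x)\qquad(l\ge n).
\end{equation}
For $l=m$ this gives $y\le\delta_m(x)/X^4$. In particular $3D\subset\T_m$. Let $\epsilon$ be a small universal constant.

\step{Case 1: $\B(z_0,\epsilon d_0)\subset\T_{m+1}$}
By Lemma \ref{high}(c), $Y_{m+1}(z_0)\gsim X$, so $Y_{m+1}(z_0)\ge U^+$. The single disk $D_{m+1}(z_0)$ suffices.

\step{Case 2: $\B(z_0,\epsilon d_0)\not\subset\T_{m+1}$}
We claim that for each $z\in\B(z_0,\epsilon d_0)$ there is $z'$ with
$$Y_{m+1}(z')\ge X,\qquad|z-z'|\lsim d_{m+1}(z'),\qquad D_{m+1}(z')\subset D.$$
The lemma then follows from Vitali's covering lemma, applied to the disks $\B(z',Cd_{m+1}(z'))$.

If $z\in\T_{m+1}$, then $d_{m+1}(z)\le2\epsilon d_0$. If also $Y_{m+1}(z)\ge X$, take $z'=z$. In the remaining cases we choose a point $w\in D\setminus\T_{m+1}$. If $z\notin\T_{m+1}$, let $w=z$. If $Y_{m+1}(z)<X$, consider the arc
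$$\{w\in\partial\T_{m+1}:|\Phi_{m+1}(w)-\Phi_{m+1}(z)|\le2X\}.$$
It has harmonic measure $\gsim1$ from $z$ in $\T_{m+1}$. By Beurling's estimate it contains a point $w$ with $|w-z|\lsim d_{m+1}(z)$. We fix $\epsilon$ so small that $w\in D$.

Apply Lemma \ref{chart} to $w$. By (i) or (iii), $|z-z'|\lsim d'$. By Lemma \ref{high}(a), every point of $3D$ is within distance $CU^{-\vartheta}d_0$ of $\ZZ$. So (ii), with $u=\min\{d',d_0/2\}$, gives $d'\lsim U^{-\vartheta}d_0$. Hence $D_{m+1}(z')\subset D$, and the claim is proved.
\end{proof}

\begin{proposition}\label{area}
There is a universal $R$ with the following property. For $k<N\le\infty$ there is a measurable set $A_k(N)\subset\Omega$, within $d_\Omega$-distance $R$ of $\zeta_k$, such that $\iota(A_k(N))\subset T_N$. Its hyperbolic area $\mu_k(N)$ satisfies:
\begin{itemize}
\item[(1)] if $N<\infty$ and at most $B$ of the entries $a_{k+2},\dots,a_{N+1}$ have $\log^*a_l>B$, then
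$$\mu_k(N)\ge C^{-1-B-\log^*(N-k)};$$
\item[(2)] if $\eta_k/\eta_{k+j}\le e^{Lj}$ for all $j\ge0$, then $\mu_k(\infty)$ has a positive lower bound depending only on $L$.
\end{itemize}
\end{proposition}
\begin{proof}
Fix a large universal $U_0$. Put $z_*=\Phi_k^{-1}(-iU_0)$, $D_*=D_k(z_*)$ and
$$A_k(N)=\iota\circ\ee(D_*\cap\T_N).$$

\step{Step 1: The position of $A_k(N)$}
By Proposition \ref{coord}(ii), $d_{\T_k}(z_*,w_k)$ is bounded in terms of $U_0$. So $d_k(z_*)\asymp r_k$ and $|z_*|\lsim r_k$, with constants depending on $U_0$. We enlarge $n_*$ so that $3D_*$ lies in a small neighborhood of $0$, where $\ee$ is uniformly bi-Lipschitz. Since $Y_k(0)\lsim1$ and $U_0$ is large, $0\notin3D_*$.

Let $z\in D_*$. By Lemma \ref{high}(a), there is $z_1\in\ZZ$ with $|z-z_1|\lsim U_0^{-\vartheta}d_k(z_*)$. By Lemma \ref{john}, the point $a=\iota(\ee(z_1))$ satisfies $d(a,Z)\asymp|a-c|\gsim d_k(z_*)$. The constants in these two estimates do not depend on $U_0$. So for $U_0$ large, $\iota(\ee(z))$ lies in $\Omega$, within $d_\Omega$-distance $1$ of $a$. As $|a-c|\asymp r_k$, Theorem \ref{DLi} and Lemma \ref{john} show that $d_\Omega(a,\zeta_k)$ is bounded. This gives $R$, and also
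$$\mu_k(N)\asymp\area(D_*\cap\T_N)/\area(D_*).$$

\step{Step 2: Iterate Lemma \ref{stepl}}
Put $n_0=k$, $U_{j+1}=U_j^+$ and $X_j=U_{j+1}^2$. Let $n_{j+1}$ be the least integer with $\eta_{n_j}/\eta_{n_{j+1}}>X_j$. By induction, a proportion at least $C^{-j}$ of $D_*$ is covered by disjoint disks $D_{n_j}(z)$ with $Y_{n_j}(z)\ge U_j$. These disks lie in $\T_N$ as soon as $n_{j+1}>N$.

\step{Step 3: Proof of (1)}
Call an entry exceptional if $\log^*a_l>B$. The product of the numbers $a_l+1$ over the other entries among $a_{k+2},\dots,a_{N+1}$ has $\log^*$ at most $B+\log^*(N-k)+C$. Since $U_{j+2}\ge e^{U_j}$, this product is less than $X_j$ for all $j\ge j_0$, where $j_0\le2B+2\log^*(N-k)+C$.

Recall that $\eta_l/\eta_{l+1}<a_{l+2}+1$. So if $j\ge j_0$ and $n_{j+1}\le N$, some $a_{l+2}$ with $n_j\le l<n_{j+1}$ is exceptional. This happens for at most $B$ values of $j$. Hence $n_{j+1}>N$ for some $j\le j_0+B$, and (1) follows.

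\step{Step 4: Proof of (2)}
We have $n_{j+1}-n_j\lsim\log X_j$, and hence $n_{j+1}-k\lsim\log X_j$. The hypothesis gives $\eta_{n_j}/\eta_{n_{j+1}}\le X_j^{CL}$. Let $j\ge j(L)$ be large and let $Y_{n_j}(z)\ge U_j$. By \eqref{deep} with $l=n_{j+1}$, we have $3D_{n_j}(z)\subset\T_{n_{j+1}}$. By Lemma \ref{high}(c), $Y_{n_{j+1}}\ge U_{j+1}$ on all of $D_{n_j}(z)$. Repeating this for each point of the disk, we find
$$D_{n_j}(z)\subset\bigcap_n\T_n=\ZZ.$$
So $\mu_k(\infty)\gsim C^{-j(L)}$.
\end{proof}

\section{Orbits of escaping points}\label{s5}
\subsection{Visits to the critical point}
\begin{lemma}\label{one}
For every $\epsilon\in(0,1]$ there is $\epsilon'\in(0,\epsilon)$, depending only on $\epsilon$, such that $f(T_k^{\epsilon'})\subset T_k^\epsilon$ and $T_k^{\epsilon'}\subset f(T_k^\epsilon)$ for all $k$.
\end{lemma}
\begin{proof}
Since $f(Z)=Z$, it is enough to consider $z=\psi(x+iy)$ with $|x|\le1/2$ and $0<y<\epsilon'\delta_k(x)$.

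If $|x|\ge Cy$, then (U2), Koebe's theorem and Proposition \ref{real}(c) give $f(z)=\psi(w)$ with
$$|w-g(x)|\lsim|g(x+y)-g(x)|\lsim(\epsilon')^{1/C}\delta_k(g(x)).$$
If $|x|<Cy$, then $z$ is at bounded $d_\Omega$-distance from some $\zeta_l$ with $\delta_l(0)\asymp y\lsim\epsilon'\delta_k(0)$. By Proposition \ref{real}(b), $l-k\to\infty$ uniformly as $\epsilon'\to0$. As $|f(z)-v|\lsim r_l^2$, Lemma \ref{tip} and \eqref{rk} give $f(z)\in T_{l-C}$. In both cases $f(z)\in T_k^\epsilon$ for $\epsilon'$ small.

For the second inclusion, let $I$ be one of $(x-y,x)$ and $(x,x+y)$ which misses $g(\Z)$. By (U1), $g^{-1}$ extends to a map $G:\C_I\to\C_{g^{-1}(I)}$. By the Schwarz lemma,
$$|G(x+iy)-g^{-1}(x)|\lsim|g^{-1}(I)|\lsim(\epsilon')^{1/C}\delta_k(g^{-1}(x)).$$
So $\psi(G(x+iy))$ is a preimage of $z$ in $T_k^\epsilon$.
\end{proof}

\begin{lemma}\label{visit}
There are universal $0<\epsilon_1<\epsilon_0<1$ for which Lemma \ref{one} holds with $(\epsilon,\epsilon')=(\epsilon_0,\epsilon_1)$, and such that, after enlarging $R$:
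\begin{itemize}
\item[(a)] if $z\in T_k^{\epsilon_0}\setminus T_k^{\epsilon_1}$, there is $j<q_{k+1}$ with $z,\dots,f^j(z)\in T_k$ and $d_\Omega(f^j(z),\zeta_k)\le R$;
\item[(b)] an orbit which starts in $T_k^{\epsilon_0}$ and leaves $T_k$ comes within $d_\Omega$-distance $R$ of $\zeta_k$ before it first leaves $T_k$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Write $z=\psi(x+iy)$. Let $I\subset I'$ be the intervals having $\nu$-measure $\eta_k$, respectively $2\eta_k$, on each side of $x$. Let $j<q_{k+1}$ be the first time at which $g^j(I')$ contains an integer.

For $l\le j$, extend the inverse of $g^l|_{I'}$ to a map $G$ by (U1). By Proposition \ref{real}(a) and Koebe's theorem, $G$ is univalent on a disk of radius $\asymp\delta_k(g^l(x))$ about $g^l(x)$, and $G'(g^l(x))\asymp\delta_k(x)/\delta_k(g^l(x))$. So for $\epsilon_0$ small, $x+iy=G(w)$ with
$$\im w\asymp|w-g^l(x)|\asymp\frac{y}{\delta_k(x)}\,\delta_k(g^l(x)).$$
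Thus $f^l(z)=\psi(w)\in T_k$. Now fix $\epsilon_1$ by Lemma \ref{one}. For $l=j$ we have $d(g^j(x),\Z)\lsim\delta_k(g^j(x))\asymp\delta_k(0)$, so $\psi(w)$ is at bounded distance from $\zeta_k$.

(b) Take the point of the orbit just before its first exit from $T_k^{\epsilon_0}$. By Lemma \ref{one} it is not in $T_k^{\epsilon_1}$, so (a) applies.
\end{proof}

\subsection{The area of escaping points}
The sets $A_k(N)$ need not contain large disks. We therefore replace the usual porosity argument by an inequality of John--Nirenberg type.

\begin{lemma}\label{JN}
Let $V\subset\B(z_0,s)$ and $r:V\to(0,s]$ be measurable, and put
$$\Theta(x)=\int_{\{y\in V:\,|x-y|\le r(y)\}}\frac{dA(y)}{r(y)^2}.$$
Then $\area\{\Theta\ge u\}\lsim s^2e^{-u/8\pi}$ for all $u>0$.
\end{lemma}
\begin{proof}
Expand $\int\Theta^k\,dA$ as an integral over $x,y_1,\dots,y_k$. At the cost of a factor $k!$ we may assume $r(y_1)\ge\dots\ge r(y_k)$. Then $|y_{l+1}-y_l|\le2r(y_l)$. Integration in $x$ gives a factor at most $\pi r(y_k)^2$. Integration in $y_k,\dots,y_2$, in this order, gives factors at most $4\pi r(y_{k-1})^2,\dots,4\pi r(y_1)^2$. These factors cancel the denominators, and $y_1$ ranges over $V$. So $\int\Theta^k\,dA\le k!(4\pi)^ks^2$, and
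$$\int(e^{\Theta/8\pi}-1)\,dA\le s^2.$$
Since $\Theta$ vanishes outside $\B(z_0,2s)$, the lemma follows.
\end{proof}

For $z\in T_{n_*}\setminus Z$ put $W(z)=\B(z,d(z,Z)/4)$. Enlarge $R$ so that the radii of $2W(z)$ have $\rho$-length at most $R$. By Proposition \ref{real}(a), we can fix a universal integer $b$ such that for all $k$
\begin{equation}\label{margin}
T_{k+b}\subset T_k^{\epsilon_1},\qquad f(T_{k+b})\subset T_k,\qquad d_\Omega(T_{k+b}\setminus Z,\ \C\setminus T_k)>2R.
\end{equation}

\begin{proposition}\label{descent}
Let $m<n<N\le\infty$ and $2W(z)\subset T_n$. Let $E'$ be the set of points of $2W(z)$ whose orbits leave $T_m$ without having entered $T_N$. Then
$$\area(E')\lsim\exp\Big(-\frac1C\sum_{k=m}^{n-b}\mu_k(N+2b)\Big)\area(W(z)).$$
\end{proposition}
\begin{proof}
Let $V$ be the set of points $y\notin T_{N+b}$ with $d_\Omega(y,z)\le3R$ whose orbits enter $T_{N+b}$. For $y\in V$ let $t(y)+1$ be the first entry time, and put
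$$r(y)=\frac{C_1}{\rho(f^{t(y)}(y))\,|(f^{t(y)})'(y)|}\le\frac{C_1}{\rho(y)},$$
where $C_1$ is a large universal constant. Lemma \ref{JN} applies with $s\asymp d(z,Z)$. It remains to bound $\Theta$ from below on $E'$.

Let $x\in E'$ and $m\le k\le n-b$. By Lemma \ref{visit}(b), there is a time $t_k$, up to which the orbit of $x$ avoids $T_N$, with $d_\Omega(f^{t_k}(x),\zeta_k)\le R$. For $n_*$ large, the hyperbolic ball of radius $2R$ about $\zeta_k$ is simply connected. It carries a univalent branch $G_k$ of $f^{-t_k}$ sending $f^{t_k}(x)$ to $x$. Put $V_k=G_k(A_k(N+2b))$.

Up to time $t_k$, the orbit of a point $y\in V_k$ stays within distance $2R$ of the orbit of $x$. So it avoids $T_{N+b}$, by \eqref{margin}. At the next step it lies in $f(T_{N+2b})\subset T_{N+b}$. Thus $y\in V$ and $t(y)=t_k$. Koebe's theorem gives $|x-y|\le r(y)$ if $C_1$ is large. By a change of variables,
$$\int_{V_k}\frac{dA(y)}{r(y)^2}=C_1^{-2}\mu_k(N+2b).$$
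If $V_k$ meets $V_{k'}$, then $t_k=t_{k'}$. Hence $d_\Omega(\zeta_k,\zeta_{k'})\le2R$ and $|k-k'|\lsim1$. So the sets $V_k$ have bounded overlap, and $\Theta(x)\gsim\sum_k\mu_k(N+2b)$.
\end{proof}

\section{The proofs of Theorem \ref{T3} and Corollary \ref{C1}}\label{s6}
\step{Step 1: Reduction to bounded type}
Let $\alpha$ be any irrational number and put $\alpha_j=[a_1,\dots,a_j,1,1,\dots]$. The symbols $f,Z,T_n,\dots$ now refer to $\alpha_j$, while $q_n$ refers to $\alpha$. The denominators of $\alpha_j$ are at most those of $\alpha$. By Theorem B, $Z\to H_\alpha$ as $j\to\infty$. We need two comparisons between levels and distances.
\begin{itemize}
\item[(L1)] Given $r>0$, we have $T_m\subset H_\alpha(r)$ for all large $m$ and $j$.
\item[(L2)] $T_n\supset Z(q_{n+1}^{-C}/C_\alpha)$, where $C_\alpha$ is independent of $n$ and $j$.
\end{itemize}
Since $H_\alpha$ is a full continuum, Carath\'eodory's kernel theorem shows that the Green functions of the sets $Z$ have a positive lower bound outside $H_\alpha(r)$ for large $j$. On $T_m$ they are at most $2\pi\max\delta_m\lsim\lambda^m$. This proves (L1).

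By Proposition \ref{real}(a), $\delta_{n_*}$ has a lower bound depending only on $q_{n_*+1}$. So $\delta_n\ge q_{n+1}^{-C}/C_\alpha$ by \eqref{lower}. Beurling's estimate $y\lsim d(\psi(x+iy),Z)^{1/2}$ now gives (L2).

Let $E_m$ be the set of points whose $f$-orbits leave $T_m$. Suppose that for all large $j$ we have $T_m\subset H_\alpha(r/2)$, and that $E_m$ has density at most $e$ in $W(z)$ for all $z\in T_n\setminus Z$. We claim that
\begin{equation}\label{limit}
\area(\B(x,s)\setminus K_r(H_\alpha))\lsim es^2\qquad\text{for }x\in H_\alpha,\quad s<q_{n+1}^{-C}/(2C_\alpha).
\end{equation}
Indeed, for large $j$ we have $\B(x,s)\subset Z(2s)\subset T_n$. By Besicovitch's theorem, $\B(x,s)\setminus Z$ is covered by disks $W(z)\subset\B(x,2s)$ with bounded overlap. So $\area(E_m\cap\B(x,s))\lsim es^2$. A point outside $K_r(H_\alpha)$ belongs to $E_m$ for all large $j$, and Fatou's lemma gives \eqref{limit}.

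\step{Step 2: Crossing one block}
Now let $\alpha\in\mathcal E_*$, with tame blocks $(a_k)_{N_{l-1}<k\le N_l}$ of lengths $\ell_l$. The same blocks are tame for every $\alpha_j$. We apply Proposition \ref{descent} with
\begin{equation}\label{triple}
(m,n,N)=(N_{l-1}+2b,\ N_l-b,\ N_{l+1}+b).
\end{equation}
If $\kappa$ is small, the entries involved lie in the blocks $l$, $l+1$ and $l+2$, whose lengths are at most $\ell_l$, $\ell_l^2$ and $\ell_l^4$. So Proposition \ref{area}(1) applies with $B=7\kappa\log\ell_l$. As $\ell_l\ge1/\kappa$, for small $\kappa$ it gives
$$\mu_k(N+2b)\ge C^{-1-7\kappa\log\ell_l-\log^*(3\ell_l^4)}\ge\ell_l^{-1/2}.$$
There are at least $\ell_l/2$ values of $k$. Therefore
\begin{equation}\label{eps}
\area(E')\lsim\varepsilon\area(W(z)),\qquad\text{where }\varepsilon=\exp(-\kappa^{-1/2}/C).
\end{equation}

\step{Step 3: A recursive inequality}
Given $r$, use (L1) to choose $l_0$ with $T_{N_{l_0}}\subset H_\alpha(r/2)$ for all large $j$. Fix an integer $M$, and let $E$ be the set of points which leave $T_{N_{l_0}}$ within $M$ iterates. For $l\ge l_0$, let $e_l$ be the supremum of the density of $E$ in $W(z)$ over $z\in T_{N_l}\setminus Z$. By \eqref{margin}, $e_l=0$ for large $l$. We claim that, with $C_2$ universal,
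\begin{equation}\label{rec}
e_l\le C_2(e_{l+1}+\varepsilon e_{l-1})\qquad(l>l_0).
\end{equation}

Let $z\in T_{N_l}\setminus Z$, so that $2W(z)\subset T_{N_l-b}$. For $x\in E\cap W(z)$, let $t\ge0$ be the first time at which
$$\text{(A)}\quad f^t(x)\in T_{N_{l+1}}\qquad\text{or}\qquad\text{(B)}\quad f^t(x)\notin T_{N_{l-1}+b}.$$
In case (B) we still have $f^t(x)\in T_{N_{l-1}}$. Pull $W(f^t(x))$ back along the orbit of $x$. Points of the pullback follow this orbit within distance $R$, so they stay in $T_{N_{l-1}}$ before time $t$. Those which lie in $E$ are therefore mapped into $E$ by $f^t$. By Koebe's theorem, the pullback contains a disk $D_x\subset2W(z)$ centered at $x$ in which $E$ has density $\lsim e_{l+1}$ in case (A), and $\lsim e_{l-1}$ in case (B).

In case (B), \eqref{margin} also shows that $D_x$ lies in the set $E'$ defined by \eqref{triple}. Apply Besicovitch's theorem to each case separately. Points of type (A) have area $\lsim e_{l+1}\area(W(z))$, and points of type (B) have area $\lsim e_{l-1}\area(E')$. With \eqref{eps} this proves \eqref{rec}.

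\step{Step 4: Fix $\kappa$ and conclude}
Take $\kappa$ so small that Step 2 applies, $\varepsilon\le1/4$ and $2C_2\sqrt\varepsilon<1$. By \eqref{rec}, the sequence $e_l\varepsilon^{-l/2}$ cannot attain a positive maximum at any $l>l_0$. It vanishes eventually, and $e_{l_0}\le1$. So $e_l\le2^{l_0-l}$, for all $M$ and $j$. Let $M\to\infty$ and apply \eqref{limit} with $m=N_{l_0}$ and $n=N_l$. As $l$ is arbitrary, Theorem \ref{T3} follows, with convergence uniform in $x\in H_\alpha$.\qed

\begin{proof}[The proof of Corollary \ref{C1}]
In the Cremer case the filled-in Julia set equals the Julia set, and it contains $K_r(H_\alpha)$.

Suppose $\alpha$ is Brjuno and $c_\alpha\notin\partial\Delta_\alpha$. Put $\iota_\alpha(z)=2c_\alpha-z$. Since $P_\alpha$ is injective on $H_\alpha$, we have $H_\alpha\cap\iota_\alpha(H_\alpha)=\{c_\alpha\}$. So for small $r$, $H_\alpha(r)$ misses $\iota_\alpha(\Delta_\alpha)=P_\alpha^{-1}(\Delta_\alpha)\setminus\Delta_\alpha$. Orbits in $K_r(H_\alpha)\setminus\Delta_\alpha$ are then bounded and never enter $\Delta_\alpha$. Hence they lie in the Julia set. By Theorem \ref{T3}, $c_\alpha$ is a density point of $K_r(H_\alpha)\setminus\Delta_\alpha$.
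\end{proof}

\section{The proof of Theorem \ref{T1}}
\noindent\textbf{The proof of (1).} If $c_\alpha\in\partial\Delta_\alpha$, the postcritical set lies in $\partial\Delta_\alpha$. So $H_\alpha=\overline{\Delta_\alpha}$ and $K_r(H_\alpha)=K_r(P_\alpha)$. Now apply Theorem \ref{T3}.

\medskip
\noindent\textbf{The proof of (2).} Take $r$ so small that the closure of $\Delta_\alpha(r)$ misses $c_\alpha$ and $\iota_\alpha(\Delta_\alpha)$. Then $K_r(P_\alpha)\setminus\Delta_\alpha$ lies in the Julia set. We show that it has zero area. This suffices, since $\Delta_\alpha$ has upper density at most $1/2$ at a boundary point of maximal modulus.

Almost every orbit in the Julia set converges to the postcritical set \cite[Theorem 3.9]{Mc1}. By Theorem B, almost no such orbit lands in $H_\alpha$. So it is enough to prove the following claim.

\medskip
\noindent\textbf{Claim.} \emph{An orbit of $P_\alpha$ which converges to $H_\alpha$ without landing in it accumulates at $c_\alpha$.}

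\medskip
Fix $u>0$. Choose $u'>0$ such that $H_\alpha(2u')\cap\iota_\alpha(H_\alpha(2u'))\subset\B(c_\alpha,u)$. Let $z$ be a point of the orbit from which on it stays in $H_\alpha(u')$. We use the approximations $\alpha_j$ of Section \ref{s6}. By (L1) and \eqref{rk}, there is $k$ such that for all large $j$:
\begin{itemize}
\item $z\notin T_k$ and $T_k\subset H_\alpha(u')$;
\item the hyperbolic $R$-ball about $\zeta_k$ lies in $\B(c_\alpha,u)$.
\end{itemize}
By (L2) there is $M$ with $f^M(z)\in T_{k+b}\subset T_k^{\epsilon_1}$ for all large $j$.

Let $t+1\le M$ be the first time at which the $f$-orbit of $z$ enters $T_k^{\epsilon_1}$. By Lemma \ref{one}, one of $f^t(z)$ and $\iota(f^t(z))$ lies in $T_k^{\epsilon_0}$. In the first case, Lemma \ref{visit}(a) shows that the orbit enters $\B(c_\alpha,u)$ before time $M+q_{k+1}$. In the second case, $f^t(z)\in H_\alpha(2u')\cap\iota_\alpha(H_\alpha(2u'))$ for large $j$, and we have the same conclusion. The bound on the time does not depend on $j$. Letting $j\to\infty$, the $P_\alpha$-orbit of $z$ meets $\overline{\B(c_\alpha,u)}$. This proves the claim.\qed

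\section{The proof of Theorem \ref{T2}}
If $\log q_n=O(n)$, then $\log q_{n+1}=O(\log q_n)$, so $\alpha$ is Diophantine. By \cite{He}, $c_\alpha\in\partial\Delta_\alpha$, and hence $H_\alpha=\overline{\Delta_\alpha}$. Choose $L_0$ such that $\log(1/\eta_n)\le L_0n$ for all $n\ge1$ and all the approximations $\alpha_j$. Put $L=8L_0$.

Call $k\ge1$ \emph{bad} if $\log(\eta_k/\eta_{k+l})>Ll$ for some $l\ge1$. The left side is at most $L_0(k+l)$, so $l<k$. Choosing greedily from the left, we cover the bad integers in $[1,n]$ by disjoint intervals $[k,k+l)\subset[1,2n]$ of this kind. Their total length is at most $\log(1/\eta_{2n})/L\le n/4$. For all other $k\ge n_*$, Proposition \ref{area}(2) bounds $\mu_k(\infty)$ from below in terms of $L$.

Given $r$, choose $m$ by (L1) so that $T_m\subset H_\alpha(r/2)$. Proposition \ref{descent} with $N=\infty$ shows that for $z\in T_{n+b}\setminus Z$, the density of $E_m$ in $W(z)$ is $O(e^{-\beta_0n})$. Here $\beta_0>0$ depends only on $L$, and the implied constant only on $L$ and $m$. By \eqref{limit},
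$$\area(\B(x,s)\setminus K_r(P_\alpha))=O(e^{-\beta_0n}s^2)\qquad\text{for }s<q_{n+b+1}^{-C}/(2C_\alpha).$$
Since $\log q_n=O(n)$, we may take $n$ proportional to $\log(1/s)$. The theorem follows.\qed

\appendix
\section{Real bounds for the external map}
Here we prove Proposition \ref{real}. The argument follows the lines of the Herman--\'Swi\k{a}tek theory of critical circle maps. Put $x_1=g(0)$ and $\varrho(x)=\delta_{n+1}(x)/\delta_n(x)$.

\step{Step 1: Proof of (a)}
Length in $\R/\Z$ is harmonic measure on $\partial Z$ seen from $\infty$. Comparing it with harmonic measure in $\widehat\C\setminus f^{-1}(Z)$, we get $|g^{-1}(I)|\ge|I|/2$ for every arc $I$.

Take $I^-,I,I^+$ as in Theorem \ref{DL}. For $n\ge3$ the rest of the circle contains $g^{-1}(I)$, so it has length at least $|I|/2$. The bound on the width then forces $|I^\pm|\gsim|I|$. This gives the first assertion.

Next, $\eta_n\ge3\eta_{n+3}$. So one of the two intervals of length $\delta_n(x)-\delta_{n+3}(x)$ adjacent to $[x-\delta_{n+3}(x),x+\delta_{n+3}(x)]$ has $\nu$-measure at least $\eta_{n+3}$. Thus $\delta_n-\delta_{n+3}\gsim\delta_{n+3}$, which gives the second assertion.

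\step{Step 2: Quasisymmetry away from the integers}
Let $0<x\le1/4$. By (U2), $g$ has bounded distortion on $[x/2,x]$, so $g(x)-x_1\gsim xg'(x)$. By (U1), $g$ expands the hyperbolic metrics of the intervals $(0,1)$ and $(x_1,x_1+1)$. Since $g(x)-x_1\le1/2$, this gives the reverse inequality. Hence $g$ is uniformly quasisymmetric on $[0,1/4]$, and likewise on $[-1/4,0]$.

Now let $\nu(I)=2\eta_n$ and $0\le j\le q_{n+1}$. Enlarge $I$ by $\nu$-measure $\eta_n$ on each side to an interval $I'$. Only boundedly many of the intervals $g^l(I')$, $l<j$, contain an integer. Between these times, (U1), (a) and Koebe's theorem give bounded distortion on the image of $I$. So $g^j|_I$ is a composition of boundedly many maps, each of which has bounded distortion or is a restriction of $g$ near an integer. In particular, $g^j|_I$ is uniformly quasisymmetric if no $g^l(I)$, $l<j$, has an integer in its interior.

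\step{Step 3: $\varrho(x_1)\asymp\varrho(0)$}
Let $I$ have $\nu$-measure $\eta_n$ on each side of $x_1$, and let $j=q_{n+1}-1$. Since $d(l\alpha,\Z)\ge\eta_n$ for $0<l<q_{n+1}$, both Step 2 and (U1) apply to $g^j|_I$. Koebe's theorem and quasisymmetry show that $(g^j)'\asymp|g^j(I)|/|I|$ on a neighborhood of $x_1$ of radius $\asymp|I|$. Hence $\varrho(x_1)\asymp\varrho(g^{q_{n+1}}(0))$. The last point is at $\nu$-distance $\eta_{n+1}$ from an integer, so $\varrho(g^{q_{n+1}}(0))\asymp\varrho(0)$ by (a).

\step{Step 4: $\varrho(x_1)\lsim\varrho(0)^2$}
Put $u=\delta_n(0)$. Choose $u'\asymp\delta_{n+1}(0)$ such that $[0,u']$ and $[-u',0]$ both have $\nu$-measure at least $\eta_{n+1}$. We may assume $u'<u$.

The semicircles $|w|=t$ in $\HH$, $u'<t<u$, have extremal width $\frac1\pi\log(u/u')$. Each of them meets $\mathcal B$, because $\iota(Z)$ is connected and contains both $c$ and $2c$, and $d(2c,Z)\asymp1$ by Lemma \ref{john}. So each contains two disjoint open subarcs, running from $t$ and from $-t$ to $\mathcal B$. By the series law, one of the two families of subarcs has width at least $\frac2\pi\log(u/u')$. Say it is the right one; the other case is symmetric.

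The lift $F$ maps this family to curves in $\HH$ joining $[g(u'),g(u)]$ to $\R\setminus(x_1,x_1+1)$. Such curves have width at most
$$\frac1\pi\log\frac{g(u)-x_1}{g(u')-x_1}+C\le\frac1\pi\log\frac1{\varrho(x_1)}+C.$$
This proves the inequality.

\step{Step 5: Proof of (b) and (c)}
Steps 3 and 4 give $\varrho(0)\asymp\varrho(x_1)\asymp1$, and so (b). If $\delta_{n+1}(0)<x\le\delta_n(0)$, then (a), (b) and Step 2 give $|g(\pm x)-x_1|\asymp\delta_n(x_1)$. So $g$ is uniformly quasisymmetric on $[-\delta_{n_*}(0),\delta_{n_*}(0)]$. After enlarging $n_*$, the decomposition in Step 2 proves (c) for $j\ge0$. For $j<0$ take inverses.

\step{Step 6: Proof of (d)}
By (b) and (c), $\varrho(p)\asymp1$ for all $p\in\mathcal P_n$. Let $I$ be a component of $\R\setminus\mathcal P_n$, so that $\eta_n\le\nu(I)<2\eta_n$. On $I$, the map $\phi=g^{q_{n+1}}+p_{n+1}$ is a diffeomorphism which moves points by $\nu$-distance $\eta_{n+1}$. Its Schwarzian derivative is negative, since by (U1) its inverse extends to a self-map of $\HH$ which is not M\"obius.

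We use Yoccoz's lemma \cite[\S4]{dFdM}. It concerns a diffeomorphism with negative Schwarzian which maps each of the consecutive intervals $I_1,\dots,I_a$ onto the next adjacent one. If $|I_1|$ and $|I_a|$ are comparable to the total length $L$, then $|I_l|\asymp L/\min\{l,a+1-l\}^2$.

Apply it to a maximal chain of closed fundamental intervals of $\phi$ in $I$. The hypothesis holds by (a), because $\varrho\asymp1$ at the endpoints of $I$. The conclusion, together with (a), is (d). If there is no chain of two intervals, then $J_n\asymp1$ on $I$, and (d) follows directly from (a).\qed

\end{document}
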